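# Belief propagation is optimal among polynomials of degree o(n) in sparse planted models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Decelle, Krzakala, Moore and Zdeborová predicted that belief propagation (BP) attains the best accuracy of any efficient algorithm in the sparse stochastic block model. We prove the low-degree form of this prediction: no polynomial of degree $o(n)$ has asymptotically smaller mean squared error than BP supplied with a vanishing fraction of revealed labels. The result holds for every block model with fixed parameters, and also for hypergraph block models and planted constraint satisfaction problems. For almost every block model the bound is attained, which determines the low-degree MMSE exactly. Below the Kesten–Stigum threshold it extends hardness of estimation from degree $n^c$ to the optimal range $o(n)$, and it covers planted coloring. The proof builds a scalar equivalent model, in the spirit of Fletcher and Rangan, for an arbitrary polynomial.

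## 1. Introduction

### 1.1 The model

Fix a finite label set $\Sigma$, a prior $\pi$ of full support, and an arity $k=p+1\ge2$. Fix a finite set $\mathcal Q$ of functions $\Sigma^k\to[0,\infty)$, closed under permuting arguments.

A *factor* $\alpha$ consists of a set $\{i_1<\dots<i_k\}\subset[n]$ and a type $Q\in\mathcal Q$. The labels $\sigma_1,\dots,\sigma_n$ are i.i.d. from $\pi$. Given $\sigma$, we observe independent Bernoulli variables $A_\alpha$ with means
$$q_\alpha(\sigma)=p!\,Q(\sigma_{i_1},\dots,\sigma_{i_k})/n^p .$$
We also observe independent *seeds*: $z_i=\sigma_i$ with probability $\varepsilon$, and $z_i=*$ otherwise. The usual unseeded model is $\varepsilon=0$.

The stochastic block model (SBM) is the case $k=2$, $\mathcal Q=\{Q\}$. Planted coloring has $Q(a,b)=c\mathbf 1\{a\ne b\}$. Planted $k$-SAT has the types $c\mathbf 1\{\,\cdot\ne s\}$ for $s\in\{0,1\}^k$.

A *monomial* is a product
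$$\prod_{\alpha\in B}A_\alpha\prod_{i\in S}\mathbf 1\{z_i=a_i\},\qquad a_i\in\Sigma, \tag{1}$$
and its degree is $|B|+|S|$. Fix a target $h:\Sigma^r\to\mathbb R$, such as $\mathbf 1\{\sigma_1=\sigma_2\}$. Following Schramm and Wein [SW22], let
$$\mathrm{MMSE}_{\le D}=\inf_{\deg f\le D}\mathbb E\big(f(A,z)-h(\sigma_1,\dots,\sigma_r)\big)^2 .$$

The local limit of the model is a Galton–Watson tree whose root label has law $\pi$. For each $Q\in\mathcal Q$ and $b\in\Sigma^p$, a vertex of label $a$ has $\mathrm{Poisson}(Q(a,b)\prod_l\pi_{b_l})$ child factors of type $Q$, each with $p$ children labelled $b$. Its mean number of child factors is
$$d_a=\sum_{Q,b}Q(a,b)\prod_l\pi_{b_l}.$$

Let $\mathsf{bp}(\varepsilon)$ be the minimum mean squared error for $h$ of the root labels of $r$ independent trees, given their shapes, factor types and seeds. BP computes exact posteriors on trees, so this is the limiting error of local BP (see [KMS16]).

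The function $\mathsf{bp}$ is nonincreasing. Write $\mathsf{bp}(\varepsilon+)$ for its right limit. Thus $\mathsf{bp}(0+)$ is the error of BP given an arbitrarily small symmetry-breaking hint.

### 1.2 Results

**Theorem 1.** Fix any model, any $h$, any $\varepsilon\in[0,1)$ and any $\tau>0$. There are constants $\delta>0$ and $D_0,C_1<\infty$ such that for all large $n$:

- (a) $\mathrm{MMSE}_{\le\delta n}\ge\mathsf{bp}(\varepsilon+)-\tau$.
- (b) $\mathrm{MMSE}_{\le D_0}\le\mathsf{bp}(\varepsilon)+\tau$.
- (c) $\mathrm{MMSE}_{\le C_1n}$ is within $\tau$ of the unrestricted Bayes error.

Part (a) is the main result. It needs no symmetry, positivity, stability or large-degree assumption. Parts (b) and (c) are elementary complements.

**Theorem 2.** Let $D_n\to\infty$ with $D_n=o(n)$. Then $\mathrm{MMSE}_{\le D_n}\to\mathsf{bp}(\varepsilon)$ in each of the following cases.

- (a) Any model, for all but countably many $\varepsilon\in[0,1)$.
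- (b) The unseeded SBM with matrix $cQ$, for all but countably many $c>0$, provided $Q$ has positive entries and the $d_a$ are distinct. In particular, the conclusion holds for Lebesgue-almost every SBM.
- (c) The unseeded SBM with all $d_a=d>0$ and $d\lambda^2<1$. Here $\lambda$ is the norm of the matrix $\mathsf P_{ab}=Q(a,b)\pi_b/d$ on mean-zero functions in $L^2(\pi)$, and $Q$ may have zero entries. The limit is the trivial error $\operatorname{Var}h$.

Wherever the Bayes error stays a constant below $\mathsf{bp}(0+)$, Theorem 1 shows that beating BP requires degree $\Theta(n)$. Such gaps occur below the Kesten–Stigum (KS) threshold $d\lambda^2=1$ [AS18, BMNN16]. So the range $o(n)$ cannot be enlarged to $O(n)$.

### 1.3 Previous work

The prediction that BP is computationally optimal is from [DKMZ11]. Hopkins and Steurer [HS17] located the KS threshold for low-degree testing and asked about estimation.

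Sohn and Wein [SW25] proved that degree $n^c$ gives only trivial estimation below the KS threshold, for some $c>0$. Chin, Mossel, Sohn and Wein [CMSW25] extended this to a growing number of communities. They noted that their hypotheses exclude planted coloring. Ding, Hua, Slot and Steurer [DHSS25] obtained hardness below the threshold conditionally on a low-degree conjecture. These results concern the regime in which BP learns nothing.

The exact low-degree error is known in the dense spiked Wigner model, where it equals the error of approximate message passing. Montanari and Wein [MW22] proved this for constant degree, and Li [Li26] for degree $o(n^{1/60})$. Fu, Jones, Sohn and Wein [FJSW26] reached degree $o(n)$ under a stability condition. Those theorems do not cover sparse graphs, where the state of the recursion is a distribution rather than a number.

To our knowledge, Theorem 1(a) is the first low-degree bound matching BP in sparse models where BP is nontrivial but not Bayes optimal. Theorem 2(c) improves the degree range from $n^c$ to $o(n)$ and includes planted coloring with a fixed number of colors.

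**Scope.** The results concern the mean squared error of polynomials, not all efficient algorithms. Unlike [SW25, CMSW25], we give no rate of convergence. When $\mathsf{bp}(0+)<\mathsf{bp}(0)$, as in symmetric models above the KS threshold, Theorem 1(a) still holds, but we do not construct an unseeded polynomial attaining it.

### 1.4 The idea

Fletcher and Rangan [FR12], building on Bayati and Montanari [BM11], analyze a rank-one estimation algorithm through a *scalar equivalent model*. Once self-interaction is removed, each coordinate of an iterate behaves like an estimator applied to a channel with one hidden variable. The channel evolves by a recursion in the iteration number.

We construct such a model for an arbitrary polynomial, with **degree in place of iteration number**. Removing a vertex lowers the degree of the part of the polynomial that sees that vertex's neighbors. It also advances the channel by one step of BP.

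This recursion must run for order $n$ steps, far beyond the depth at which the graph resembles a tree. Errors do not accumulate because we cancel them exactly after each step, at the price of a small amount of side information.

## 2. Three tools

In Sections 2 and 3 we assume $0<\varepsilon<1$. Put $K=\sum_Q\max Q$. We choose parameters in the following order:

- $\eta\in(0,1/|\Sigma|]$;
- an integer $N\ge\max(2,2^{p+1}K)$;
- $\kappa\in(0,1)$;
- a large $n\ge\kappa^{-2}$.

Constants $C$ and $O(\cdot)$ may depend on the model, $h,\varepsilon,\eta$ and $N$. **They never depend on $\kappa$, $n$ or the recursion depth $t$.**

An *observable* is a real function of $(A,z)$, defined on all inputs, including those of probability zero. It has a unique expansion in the monomials (1). Set $w=Np\ge k$. Let $\deg_A$ be the largest $|B|$ in this expansion, and let the *weight* $\mathrm{wt}$ be the largest $w|B|+|S|$. Both are $-\infty$ for the zero function. For a family of observables we take the maximum over the family.

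Realize $A_\alpha=\mathbf 1\{\xi_\alpha\le q_\alpha(\sigma)\}$ with independent uniform variables $\xi_\alpha$. A *pinning* of $U\subset[n]$ is the law conditioned on some value of $\sigma_U$. Under a pinning, the pairs $(\sigma_i,z_i)$ and the $\xi_\alpha$ remain independent. Expectations and $L^2$ norms $\|\cdot\|$ refer to the pinning under discussion.

### 2.1 Averaging over vertices

Let $P_i$ be the conditional expectation that integrates out $(\sigma_i,z_i)$ and all $\xi_\alpha$ with $\alpha\ni i$. Call a random variable *$v$-local* if it is a finite sum of bounded terms, each depending only on the vertices and factors inside some set of at most $v$ vertices. An observable of weight at most $v$ is $v$-local. Let $\hat\pi$ be the empirical distribution of the labels.

**Lemma 3.** Under any pinning of $U$, if $g,g_1,\dots,g_n$ are $v$-local, then
$$\Big\|\frac1n\sum_i(1-P_i)g_i\Big\|^2\le\frac vn\cdot\frac1n\sum_i\|g_i\|^2, \tag{2}$$
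$$\|(\hat\pi_b-\pi_b)g\|\le\Big(\frac{|U|}n+2\sqrt{\frac{v+1}n}\Big)\|g\|. \tag{3}$$

*Proof.* We use a version of the Hoeffding–Efron–Stein decomposition. The $P_i$ are commuting orthogonal projections. Hence the operators $\Pi_S=\prod_{i\in S}(1-P_i)\prod_{i\notin S}P_i$ give an orthogonal decomposition. A $v$-local variable has components only for $|S|\le v$. By Cauchy–Schwarz,
$$\Big\|\sum_i(1-P_i)g_i\Big\|^2=\sum_{|S|\le v}\Big\|\sum_{i\in S}\Pi_Sg_i\Big\|^2\le v\sum_i\|g_i\|^2 ,$$
which is (2). The same decomposition gives $\sum_i\|(1-P_i)g\|^2\le v\|g\|^2$.

For (3), put $g_i=(\mathbf 1\{\sigma_i=b\}-\pi_b)g$, which is $(v+1)$-local. The indices in $U$ contribute at most $|U|\|g\|/n$. For $i\notin U$,
$$P_ig_i=P_i\big[(\mathbf 1\{\sigma_i=b\}-\pi_b)(1-P_i)g\big].$$
Therefore $\|n^{-1}\sum_{i\notin U}P_ig_i\|^2\le(v/n)\|g\|^2$. Apply (2) to the remaining terms $(1-P_i)g_i$. ∎

Define $\Lambda_a=\sum_{Q,b}Q(a,b)\prod_l\hat\pi_{b_l}$. Both $\Lambda_a$ and $d_a$ lie in $[0,K]$, and $|\Lambda_a-d_a|\le C\sum_b|\hat\pi_b-\pi_b|$. So if $|U|\le\kappa^2n$ and $g$ is $2\kappa^2n$-local, then
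$$\|(\Lambda_a-d_a)g\|\le C\kappa\|g\|. \tag{4}$$

### 2.2 Class averages are nearly observable

For a family $F=(F_i)_{i\in[n]}$ of observables, define
$$\langle F\rangle_a=\frac1n\sum_i\mathbf 1\{\sigma_i=a\}F_i,\qquad |F|_a^2=\mathbb E\langle F^2\rangle_a .$$
Then $\|\langle F\rangle_a\|\le|F|_a$. The class average $\langle F\rangle_a$ uses hidden labels. Its observable substitute is
$$\mathsf S_aF=\frac1{\varepsilon n}\sum_i\mathbf 1\{z_i=a\}\Big(\varepsilon F_i|_{z_i=a}+(1-\varepsilon)F_i|_{z_i=*}\Big).$$
The map $\mathsf S_a$ does not raise $\deg_A$, and it raises weight by at most one.

**Lemma 4.** If $\mathrm{wt}\,F\le\kappa^2n$, then $\|\mathsf S_aF-\langle F\rangle_a\|\le C\kappa|F|_a$ under every pinning.

*Proof.* Write the difference termwise as $n^{-1}\sum_ig_i$. Given $\sigma$ and all other variables except $z_i$, the term $g_i$ has mean zero. Hence $P_ig_i=0$. Jensen's inequality gives $\|g_i\|\le2\varepsilon^{-1/2}\|\mathbf 1\{\sigma_i=a\}F_i\|$. Each $g_i$ is $2\kappa^2n$-local, so (2) applies. ∎

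### 2.3 Replacing one index at a time

A *source* is a finite set $X$ in which each $x$ has a vertex set $V(x)\subset[n]$ and a mass $\nu(x)\ge0$ depending only on $\sigma_{V(x)}$. A *target* is a finite set $Y$ with deterministic masses $\mu(y)\ge0$. Both total masses must be at most $2$.

For a family $f$ of observables indexed by $X$, put
$$\nu f=\sum_x\nu(x)f(x),\qquad |f|_\nu^2=\mathbb E\,\nu(f^2).$$
We use the same notation for $\mu$.

Suppose that for each $U\subset[n]$ we have a linear map $T_U$ from $X$-indexed to $Y$-indexed families of observables. The map may depend on the set $U$, but not on its labels. Say that $T_U$ is *accurate on $f$*, with constant $C$, if under every pinning of $U$,
$$|T_Uf|_\mu^2\le(1+C\kappa)|f|_\nu^2,\qquad\|\mu(T_Uf)-\nu f\|\le C\kappa|f|_\nu. \tag{5}$$

For $f$ indexed by $X^\ell$, set $f_0=f$ and define recursively
$$f_s(y_{\le s},x_{>s})=\big(T_{U_s}f_{s-1}(y_{<s},\,\cdot\,,x_{>s})\big)(y_s),\qquad U_s=U\cup\bigcup_{s'>s}V(x_{s'}).$$
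Write $T_U^\ell f=f_\ell$. We refer to each application of $T_{U_s}$ as a *call*.

**Lemma 5.** Suppose every call at stage $s$ is accurate, with constant $C$, for masses $(\nu_s,\mu_s)$. Then $T_U^\ell$ satisfies (5) on $f$ for $(\bigotimes_s\nu_s,\bigotimes_s\mu_s)$, with a constant depending only on $C$ and $\ell$.

*Proof.* Let $\omega_s=\mu_1\otimes\dots\otimes\mu_s\otimes\nu_{s+1}\otimes\dots\otimes\nu_\ell$. At stage $s$, fix the other indices $u=(y_{<s},x_{>s})$. Their product mass $\omega(u)$ depends only on $\sigma_{U_s}$.

Condition on $\sigma_{U_s}$ and apply (5), with its second inequality squared. Multiply by $\omega(u)$, take expectations, and sum over $u$. Using Cauchy–Schwarz and $\sum_u\omega(u)\le2^\ell$ for the second inequality, we obtain
$$|f_s|^2_{\omega_s}\le(1+C\kappa)|f_{s-1}|^2_{\omega_{s-1}},\qquad \|\omega_sf_s-\omega_{s-1}f_{s-1}\|\le2^{\ell/2}C\kappa|f_{s-1}|_{\omega_{s-1}} .$$
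Iterate the first bound and sum the second over $s$. ∎

## 3. The scalar equivalent model

### 3.1 The channels

A *channel* is a family $(W_a)_{a\in\Sigma}$ of probability measures on a common output set. We define channels $W_t$ on finite sets $Y_t$, starting with a one-point set $Y_0$.

Given $W_t$, adjoin a separate copy of $\Sigma$ on which the label is revealed:
$$\bar Y_t=Y_t\sqcup\Sigma,\qquad M_{t,a}=\pi_aW_{t,a}+\eta\,\delta_a .$$
On $Z_t=\{\varnothing\}\sqcup(\mathcal Q\times\bar Y_t^p)$, define the probability measures
$$\mu_{t,a}(Q,y)=\frac1N\sum_{b\in\Sigma^p}Q(a,b)\prod_lM_{t,b_l}(y_l),\qquad\mu_{t,a}(\varnothing)=1-\frac{d_a^\eta}N ,$$
where $d_a^\eta=\sum_{Q,b}Q(a,b)\prod_l(\pi_{b_l}+\eta)\le N/2$. Let $\rho_a=\varepsilon\delta_a+(1-\varepsilon)\delta_*$ be the law of a seed, and set
$$Y_{t+1}=(\Sigma\cup\{*\})\times Z_t^N,\qquad W_{t+1,a}=\rho_a\otimes\mu_{t,a}^{\otimes N}.$$
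So a vertex has a seed and $N$ *slots*. Each slot is empty or holds a child factor.

The next proposition converts a polynomial family indexed by vertices into one indexed by channel outputs. Class averages are preserved up to the error in Lemma 4, and second moments do not increase in any class.

**Proposition 6.** Fix $\varepsilon$ and $\eta$. Take $N$ sufficiently large, then $\kappa$ sufficiently small, then $n$ sufficiently large. For all $t\ge0$ and $U\subset[n]$ there are linear maps $\Phi_{t,U}$, from $[n]$-indexed to $\bar Y_t$-indexed families of observables, such that:

1. $\Phi_{t,U}$ does not raise $\deg_A$, and it raises weight by at most one.
2. $M_{t,a}(\Phi_{t,U}F)=\mathsf S_aF$ for every $a$ and $F$.
3. If
$$\deg_AF<t,\qquad\mathrm{wt}\,F\le\kappa^2n,\qquad|U|+tw\le\kappa^2n, \tag{6}$$
then $|\Phi_{t,U}F|_{M_{t,a}}\le|F|_a$ for every $a$ and every pinning of $U$.

Under (6), properties 2 and 3 and Lemma 4 show that $\Phi_{t,U}$ is accurate on $F$. The source is $\nu(j)=\mathbf 1\{\sigma_j=a\}/n$ with $V(j)=\{j\}$, and the target is $M_{t,a}$. The accuracy constant is that of Lemma 4, so it is independent of $t$.

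### 3.2 Proof of Proposition 6

For $t=0$, let $\Phi_{0,U}F$ vanish on $Y_0$ and equal $\mathsf S_aF/\eta$ at $a\in\Sigma$. Properties 1 and 2 are clear. Condition (6) forces $F=0$, so property 3 holds.

Assume that the maps $\Phi_{t,U}$ have been constructed. We define $\Phi_{t+1,U}F$ in four steps. The definitions and the bounds on degree and weight apply to every $F$. In the norm estimates we assume (6) with $t+1$ in place of $t$, and we fix a label $a$ and a pinning of $U$.

**Step 1: remove a vertex.** Let $X=\{\varnothing\}\sqcup(\mathcal Q\times[n]^p)$. Make it a source by setting $V(\varnothing)=\emptyset$, $V(Q,j)=\{j_1,\dots,j_p\}$, and
$$\nu_a(\varnothing)=1-\frac{d_a}N,\qquad\nu_a(Q,j)=\frac{Q(a,\sigma_{j_1},\dots,\sigma_{j_p})}{Nn^p}.$$
Then $\nu_a(\varnothing)\ge1/2$ and $\nu_a(X)=1+(\Lambda_a-d_a)/N$.

Fix a vertex $i$. If $i,j_1,\dots,j_p$ are distinct, then $(Q,j)$ *names* the factor on these vertices whose type, with arguments in this order, is $Q$. All other elements of $X$ name nothing. Each factor containing $i$ has exactly $p!$ names.

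For $\zeta\in\Sigma\cup\{*\}$ and $x\in X^N$, obtain $f_i(\zeta,x)$ from $F_i$ by two substitutions. Set $z_i=\zeta$. For each $\alpha\ni i$, set $A_\alpha=1$ if some $x_s$ names $\alpha$, and $A_\alpha=0$ otherwise. Put
$$f=\frac1n\sum_{i\notin U}f_i .$$

A monomial of $F_i$ with no factor at $i$ contributes a term independent of $x$. Every other monomial vanishes when all slots are empty, and in general vanishes or loses at least one factor. So, with $c_\zeta=f(\zeta,\varnothing,\dots,\varnothing)$,
$$f(\zeta,x)=c_\zeta+f'(\zeta,x),\qquad\deg_Af'\le\deg_AF-1,\qquad\mathrm{wt}\,f'\le\mathrm{wt}\,F-w. \tag{7}$$

Let $\omega_a=\rho_a\otimes\nu_a^{\otimes N}$. We claim that
$$\pi_a|f|^2_{\omega_a}\le(1+e_N+C\kappa)|F|_a^2,\qquad\|\pi_a\omega_af-\langle F\rangle_a\|\le(e_N+C\kappa)|F|_a , \tag{8}$$
where $e_N$ depends only on the model and $N$, and $e_N\to0$ as $N\to\infty$.

To prove this, fix $i\notin U$, and let $\sigma'$ be $\sigma$ with $\sigma_i$ replaced by $a$. Let $B$ be a set of $m\le N$ factors containing $i$, and put $q(B)=\prod_{\alpha\in B}q_\alpha(\sigma')$.

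We have $\sum_{\alpha\ni i}q_\alpha(\sigma')=\Lambda_a(\sigma')+O(1/n)$ and $\max_\alpha q_\alpha=O(1/n)$. Condition on $\sigma_i=a$ and on all variables that $P_i$ does not integrate. The set of present factors at $i$ then equals $B$ with probability
$$q(B)\,e^{-\Lambda_a(\sigma')}\,(1+O(1/n)).$$

Under $\nu_a$, a slot names $\alpha$ with mass $q_\alpha(\sigma')/N$, and names nothing with mass $1-d_a/N+O(1/n)$. Hence the $N$ slots name exactly the set $B$ with mass
$$q(B)\,\frac{(N)_m}{N^m}\Big(1-\frac{d_a}N\Big)^{N-m}(1+O(1/n)),$$
where $(N)_m=N(N-1)\cdots(N-m+1)$. For the lower bound, count assignments without repetitions. For the upper bound, choose one slot for each member of $B$, and let every other slot name nothing or a member of $B$. Sets with $m>N$ have mass zero.

So the slot mass equals the true conditional probability multiplied by $\beta(m)e^{\Lambda_a(\sigma')-d_a}(1+O(1/n))$, where
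$$\beta(m)=\frac{(N)_m}{N^m}\Big(1-\frac{d_a}N\Big)^{N-m}e^{d_a}\ \ (m\le N),\qquad\beta(m)=0\ \ (m>N).$$
For fixed $m$, $\beta(m)\to1$ as $N\to\infty$. Uniformly in $m$,
$$\beta(m)\le\exp\Big(\frac{md_a}N-\frac{m(m-1)}{2N}\Big)\le e^{(K+1)^2/(2N)} .$$

Let $m_i$ be the number of present factors at $i$. Put $g_i=\mathbf 1\{\sigma_i=a\}F_i$ and $R_i=\beta(m_i)e^{\Lambda_a-d_a}$. The comparison above gives the pointwise bounds
$$\pi_a\omega_a(f_i^2)\le(1+C/n)P_i(R_ig_i^2),\qquad|\pi_a\omega_af_i-P_i(R_ig_i)|\le(C/n)P_i|g_i|. \tag{9}$$

By (4), $\|(e^{\Lambda_a-d_a}-1)g_i\|\le C\kappa\|g_i\|$. Thus
$$\mathbb ER_ig_i^2\le e^{(K+1)^2/(2N)}(1+C\kappa)\|g_i\|^2.$$
Since $f^2\le n^{-1}\sum_{i\notin U}f_i^2$, the first bound in (8) follows.

Next, $P_im_i\le K$. By Markov's inequality and the two properties of $\beta$, we may choose $e_N\to0$ so that also $P_i[(\beta(m_i)-1)^2]\le e_N^2$. Conditional Cauchy–Schwarz, (4) and (9) now give
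$$\|\pi_a\omega_af_i-P_ig_i\|\le(e_N+C\kappa)\|g_i\|.$$
Sum over $i\notin U$ and divide by $n$. By (2), replacing $P_ig_i$ by $g_i$ in this average costs at most $C\kappa|F|_a$. Restoring the indices in $U$ costs at most $\sqrt{|U|/n}\,|F|_a\le\kappa|F|_a$. This proves (8).

**Step 2: replace one slot.** Let $u$ be a family of observables indexed by $X$. Put $c=u(\varnothing)$ and $H=u-c$. For $U'\subset[n]$, define a family indexed by $Z_t$:
$$\Psi_{U'}u=c+H',\qquad H'(\varnothing)=0,\qquad H'(Q,\cdot)=\Phi^p_{t,U'}\big(H(Q,\cdot)\big).$$
The map $\Psi_{U'}$ is linear and fixes families that do not depend on the index. It does not raise $\deg_A$, and it raises weight by at most $p$.

Suppose that $\mathrm{wt}\,u\le\kappa^2n$, that $|U'|\le\kappa^2n$, and that all the calls to $\Phi_t$ satisfy (6). We show that $\Psi_{U'}$ is accurate on $u$ for $(\nu,\mu)=(\nu_a,\mu_{t,a})$.

Apply Lemma 5 to $H(Q,\cdot)$ for each $b\in\Sigma^p$, and sum with coefficients $Q(a,b)/N$. This yields
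$$|H'|_\mu^2\le(1+C\kappa)|H|_\nu^2,\qquad\|\mu H'-\nu H\|\le C\kappa|H|_\nu .$$
Since $\nu(\varnothing)\ge1/2$, we have $\|c\|^2\le2|u|_\nu^2$ and $|H|_\nu\le3|u|_\nu$. By (4), $\|(1-\nu(X))c\|\le C\kappa\|c\|$. Accuracy now follows from the identities
$$\mu(\Psi_{U'}u)-\nu u=(1-\nu(X))c+(\mu H'-\nu H),$$
$$|\Psi_{U'}u|_\mu^2-|u|_\nu^2=\mathbb E[(1-\nu(X))c^2]+2\,\mathbb E[c(\mu H'-\nu H)]+|H'|_\mu^2-|H|_\nu^2 .$$

**Step 3: replace all slots.** Define a family indexed by $Y_{t+1}$ by
$$\varphi(\zeta,\cdot)=\Psi_U^Nf(\zeta,\cdot).$$
This involves $Np=w$ successive stages of calls to $\Phi_t$. The term $c_\zeta$ in (7) is carried along unchanged and never enters such a call. Only $f'$ is transformed.

By (7) and property 1, everything obtained from $f'$ has $A$-degree at most $\deg_AF-1$ and weight at most $(\mathrm{wt}\,F-w)+w$. In particular,
$$\deg_A\varphi\le\deg_AF,\qquad\mathrm{wt}\,\varphi\le\mathrm{wt}\,F. \tag{10}$$
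Every pinned set that occurs has size at most $|U|+w$. Therefore every call to $\Phi_t$ satisfies (6), and Step 2 applies to every call to $\Psi$.

Apply Lemma 5 and average over $\zeta\sim\rho_a$. Writing $W_a=W_{t+1,a}$, we get
$$|\varphi|^2_{W_a}\le(1+C\kappa)|f|^2_{\omega_a},\qquad\|W_a\varphi-\omega_af\|\le C\kappa|f|_{\omega_a}.$$
Put $\gamma=\eta/9$. Take $N$ so large that $e_N\le\gamma/2$, and then take $\kappa$ small. These choices do not depend on $t$. By (8) and Lemma 4,
$$\pi_a|\varphi|^2_{W_a}\le(1+\gamma)|F|_a^2,\qquad\|\pi_aW_a\varphi-\mathsf S_aF\|\le\gamma|F|_a,\qquad\|\mathsf S_aF\|\le2|F|_a. \tag{11}$$

**Step 4: cancel the errors.** Shrink $\varphi$ slightly, and correct its means on the revealing outputs. That is, define
$$(\Phi_{t+1,U}F)(y)=(1-\gamma)\varphi(y)\quad(y\in Y_{t+1}),$$
$$(\Phi_{t+1,U}F)(b)=\frac{\mathsf S_bF-(1-\gamma)\pi_bW_b\varphi}{\eta}\quad(b\in\Sigma).$$
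These are observables, and they depend linearly on $F$. Property 1 follows from (10), and property 2 holds by construction.

By (11), the numerator at $b=a$ has norm at most $3\gamma|F|_a$. The measure $M_{t+1,a}$ gives no mass to the other elements of $\Sigma$. Hence
$$|\Phi_{t+1,U}F|^2_{M_{t+1,a}}\le\Big((1-\gamma)^2(1+\gamma)+\frac{9\gamma^2}\eta\Big)|F|_a^2\le\big((1-\gamma)+\gamma\big)|F|_a^2 .$$
This is property 3. ∎

## 4. Proof of Theorem 1(a)

We first compare $W_t$ with the true tree. For a channel $W$ with output set $Y$, let $\mathcal B_\varepsilon W$ output a seed of rate $\varepsilon$ and an independent Poisson process on $\mathcal Q\times Y^p$ with intensity
$$I_a(Q,y)=\sum_bQ(a,b)\prod_l\pi_{b_l}W_{b_l}(y_l).$$
This is density evolution for BP. The channel $\mathcal B_\varepsilon^tW_0$ observes the tree to depth $t$, with seeds at depths less than $t$.

One channel is a *degradation* of another if it is obtained from it by random post-processing that does not use the label. The map $\mathcal B_\varepsilon$ preserves this relation.

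**Lemma 7.** Let $0<\varepsilon<\varepsilon'<1$. There are $\eta_0>0$ and $N_0$ such that, for $\eta\le\eta_0$, $N\ge N_0$ and all $t$, the channel $W_t$ is a degradation of $\mathcal B_{\varepsilon'}^tW_0$.

*Proof.* By induction, it suffices to show that $W_{t+1}$ is a degradation of $\mathcal B_{\varepsilon'}W_t$. We use Doeblin's minorization argument. Define $\theta>0$ by $(1-\varepsilon)(1-\theta)=1-\varepsilon'$.

Fix $L\le N$, and process the output of $\mathcal B_\varepsilon W_t$ as follows. If it has at most $L$ points, place them in uniformly random distinct slots. Otherwise leave all $N$ slots empty. Call the resulting channel $W'$.

Consider an output with seed $\zeta$ and $1\le m\le L$ occupied slots, holding $v_1,\dots,v_m\in\mathcal Q\times Y_t^p$. Its probabilities under $W'_a$ and $W_{t+1,a}$ are $\rho_a(\zeta)\prod_lI_a(v_l)$ multiplied by, respectively,
$$\frac{e^{-d_a}}{(N)_m}\qquad\text{and}\qquad\frac{(1-d_a^\eta/N)^{N-m}}{N^m}.$$
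For $m=0$, add $\mathbb P(\mathrm{Poisson}(d_a)>L)$ to the first expression.

Take $L$ large, and then $\eta$ small and $N$ large. We obtain $W_{t+1,a}\ge(1-\theta)W'_a$ for all $a$ and $t$. Thus $W_{t+1,a}=(1-\theta)W'_a+\theta W''_a$ for some channel $W''$.

From a seed of rate $\varepsilon'$ one can generate two independent seeds of rates $\varepsilon$ and $\theta$. If the second reveals $a$, sample from $W''_a$. Otherwise produce the output of $W'$. ∎

Now fix $\varepsilon\in[0,1)$ and $\tau>0$. Choose $\varepsilon'\in(\varepsilon,1)$ with $\mathsf{bp}(\varepsilon')\ge\mathsf{bp}(\varepsilon+)-\tau/3$. If $\varepsilon=0$, add seeds of rate $\varepsilon'/2$, which can only lower $\mathrm{MMSE}_{\le D}$. So we may assume that $0<\varepsilon<\varepsilon'$.

Choose $\eta\le\eta_0$ with $\|h\|_\infty^2((1+\eta|\Sigma|)^r-1)\le\tau/3$. Then choose $N\ge N_0$ and $\kappa$ as in Proposition 6. Put $\delta=\kappa^2/(2w)$, $D=\lfloor\delta n\rfloor$ and $t=D+1$.

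Let $f$ have degree at most $D$. We may assume $\|f\|\le2\|h\|_\infty$, since otherwise the zero polynomial is better. For distinct $j_1,\dots,j_r$, relabel the vertices to obtain a polynomial $F(j)$ such that
$$(F(j),\sigma_{j_1},\dots,\sigma_{j_r})\overset{d}{=}(f,\sigma_1,\dots,\sigma_r).$$
Set $F(j)=0$ on the other tuples, which form an $O(1/n)$ fraction of $[n]^r$.

We have $\mathrm{wt}\,F\le wD$, and $tw+r\le\kappa^2n$ for large $n$. Hence all calls in $\Phi^r_{t,\emptyset}F$ satisfy (6). Define a deterministic function on $\bar Y_t^r$ by
$$\psi(y)=\mathbb E\big[(\Phi^r_{t,\emptyset}F)(y)\big].$$
For $b\in\Sigma^r$, let $M_b=\bigotimes_lM_{t,b_l}$. Lemma 5 and Jensen's inequality give
$$\sum_bM_b(\psi^2)\le\mathbb Ef^2+C\kappa,\qquad\Big|\sum_bh(b)M_b\psi-\mathbb E[fh]\Big|\le C\kappa .$$
By the choice of $\eta$, we also have $\sum_bh(b)^2M_b(1)\le\mathbb Eh^2+\tau/3$. Expanding the square gives
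$$\sum_bM_b\big((\psi-h(b))^2\big)\le\mathbb E(f-h)^2+\tau/3+C\kappa .$$

Since $M_{t,a}\ge\pi_aW_{t,a}$, the left side is at least the error of $\psi$ as an estimator of $h$ from $r$ independent uses of $W_t$. By Lemma 7, that error is at least $\mathsf{bp}(\varepsilon')$. Taking $\kappa$ small enough that $C\kappa\le\tau/3$ completes the proof. ∎

## 5. Proof of Theorem 1(b) and (c)

**Part (b).** The depth-$t$ neighborhood of $i$ consists of the vertices at distance less than $t$, their seeds, and all present factors meeting them. For fixed $t$, the labelled neighborhoods of $1,\dots,r$ converge in total variation to independent trees. This is the standard exploration coupling: rare independent factors converge to Poisson counts, and the probability of revisiting a vertex tends to zero.

By martingale convergence, the posterior mean given the depth-$t$ trees has error close to $\mathsf{bp}(\varepsilon)$ when $t$ is large. Set it to zero outside a large finite set of tuples of trees. We obtain an estimator with limiting error at most $\mathsf{bp}(\varepsilon)+\tau/2$.

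This estimator is a finite linear combination of products of $r$ indicators $J_{i,T}$, each saying that the neighborhood of $i$ is a given finite seeded tree $T$. By Hölder's inequality, it suffices to approximate each $J_{i,T}$ in $L^{2r}$ by polynomials of bounded degree, uniformly in $n$.

Write
$$J_{i,T}=\sum_H\mathbf 1_H\,\mathbf 1\{x_H=0\}.$$
Here $H$ ranges over the possible copies of $T$ rooted at $i$, and $\mathbf 1_H$ indicates that its factors and seed values occur. The variable $x_H$ counts present factors outside $H$ that meet a vertex of $H$ of depth less than $t$.

Replace $\mathbf 1\{x=0\}$ by $\sum_{l\le L}(-1)^l\binom xl$. This gives a polynomial of degree at most $L+O_T(1)$. The replacement is exact for integers $0\le x\le L$, and otherwise errs by at most $2^x\le2^{-L}4^x$. So the total error is at most
$$2^{-L}\sum_H\mathbf 1_H4^{x_H}.$$

The last sum has a $2r$-th moment bounded uniformly in $n$. Indeed, a union of $2r$ copies is connected. If it has $e$ factors, it has at most $pe$ vertices besides $i$, and it is present with probability $O(n^{-pe})$. Given the labels and the presence of this union, each $x_H$ is a bounded constant plus a sum of independent Bernoulli variables with bounded total mean. It therefore has bounded exponential moments. Taking $L$ large proves (b).

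**Part (c).** Extend the posterior mean by zero on impossible inputs, and expand it as $\sum_Bg_B(z)\prod_{\alpha\in B}A_\alpha$. Möbius inversion gives $|g_B|\le2^{|B|}\|h\|_\infty$. Keep only the terms with $|B|\le cn$. The result has degree at most $(c+1)n$.

Let $E$ be the number of present factors. The truncation is exact when $E\le cn$, and otherwise errs by at most $3^E\|h\|_\infty$. Given $\sigma$, the variable $E$ is a sum of independent Bernoulli variables with total mean at most $Kn$. Hence
$$\mathbb E[9^E\mathbf 1\{E>cn\}]\le e^{-cn}\,\mathbb E(9e)^E\le e^{-cn+9eKn},$$
which tends to zero for large $c$. ∎

## 6. Proof of Theorem 2

By Theorem 1, it suffices to show in each case that $\mathsf{bp}(\varepsilon+)=\mathsf{bp}(\varepsilon)$. Part (a) follows because a monotone function has at most countably many discontinuities.

### Part (b)

Write $\mathsf{bp}_c$ for the function associated with $cQ$. Randomly deleting edges shows that $c\mapsto\mathsf{bp}_c(0)$ is nonincreasing. We prove that
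$$\mathsf{bp}_c(0+)\ge\mathsf{bp}_{c'}(0)\qquad\text{whenever }c'>c. \tag{12}$$
This gives $\mathsf{bp}_c(0+)=\mathsf{bp}_c(0)$ at every continuity point of $c\mapsto\mathsf{bp}_c(0)$. The almost-everywhere statement then follows by Fubini's theorem.

Rescale so that $c=1$ and $c'=1+\theta$. In the seeded trees, conditioning on no root being seeded changes the error by $O(\varepsilon)$. Descendants of a seeded vertex are irrelevant by the Markov property. What remains is an unseeded tree with matrix $(1-\varepsilon)Q$. Each vertex of label $a$ carries an extra observation, a Poisson process on $\Sigma$ with intensity
$$b\mapsto\varepsilon Q(a,b)\pi_b. \tag{13}$$

Now take the unseeded tree with matrix $(1+\theta)Q$. Independently for each child, do one of three things:

- keep it, with probability $(1-\varepsilon)/(1+\theta)$;
- record only its number of children, with probability $\theta/(1+\theta)$;
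- discard it otherwise.

This gives a tree with the same law as before. The extra observation is now a Poisson process on $\mathbb N$ with intensity
$$l\mapsto\theta\sum_bQ(a,b)\pi_b\,u_b(l),\qquad u_b=\mathrm{Poisson}((1+\theta)d_b). \tag{14}$$

We claim that for small $\varepsilon$, replacing (13) by (14) at one vertex cannot increase the optimal error. A Poisson process of finite intensity $I$ is the total-variation limit, as $m\to\infty$, of the occupied values of $m$ independent slots, each equal to $v$ with probability $I(v)/m$ and otherwise empty. So it suffices to replace one slot.

The $d_b$ are distinct. By the Vandermonde determinant, there are finitely supported functions $g_b$ with $\sum_lu_{b'}(l)g_b(l)=\mathbf 1\{b=b'\}$.

Regard a bounded estimator $\phi$ as a function of the slot, with all other observations fixed. Put $\Delta_b=\phi(b)-\phi(\varnothing)$, and define
$$\phi'(\varnothing)=\phi(\varnothing),\qquad\phi'(l)=\phi(\varnothing)+\frac\varepsilon\theta\sum_b\Delta_bg_b(l).$$
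Conditionally on all labels and all other observations, $\phi'$ and $\phi$ have the same mean. Under the same conditioning,
$$\mathbb E(\phi'-\phi(\varnothing))^2\le\frac{C_\theta\varepsilon^2}{m}\sum_b\Delta_b^2\le\frac\varepsilon m\sum_bQ(a,b)\pi_b\Delta_b^2=\mathbb E(\phi-\phi(\varnothing))^2 .$$
The middle inequality holds for small $\varepsilon$, independently of $m$, because $Q$ is positive. So $\phi'$ has no larger squared error, and the claim follows.

Truncate the trees at a finite depth, condition on their shapes, and make the finitely many replacements. Letting the depth grow gives $\mathsf{bp}_1(\varepsilon)\ge\mathsf{bp}_{1+\theta}(0)-O(\varepsilon)$. This proves (12).

### Part (c)

We use a $\chi^2$ recursion, in the spirit of robust reconstruction on trees [JM04]. For a channel $W$, put
$$\bar W=\sum_a\pi_aW_a,\qquad\ell_a=W_a/\bar W-1,\qquad\chi(W)=\sum_a\pi_a\bar W(\ell_a^2)\le|\Sigma|-1 .$$
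Write $\chi=\chi(W)$, and note that $\sum_a\pi_a\ell_a=0$.

Take as reference law the Poisson process of intensity $d\bar W$, with points $y_i$. Relative to it, $(\mathcal B_0W)_a$ has density $L_a=\prod_i(1+(\mathsf P\ell)_a(y_i))$. Under the reference law,
$$\mathbb EL_aL_b=e^{\Gamma_{ab}},\qquad\Gamma_{ab}=d\,\bar W\big((\mathsf P\ell)_a(\mathsf P\ell)_b\big).$$
We have $|\Gamma_{ab}|\le C\chi$, $\sum_a\pi_a\Gamma_{ab}=0$, and $\sum_a\pi_a\Gamma_{aa}\le d\lambda^2\chi$. With $\bar L=\sum_a\pi_aL_a$, it follows that
$$\mathbb E(\bar L-1)^2\le C\chi^2,\qquad\sum_a\pi_a\mathbb E(L_a-\bar L)^2\le d\lambda^2\chi+C\chi^2 .$$
Since $|L_a-\bar L|\le\bar L/\pi_a$,
$$\frac{(L_a-\bar L)^2}{\bar L}\le(L_a-\bar L)^2+\frac{|L_a-\bar L|\,|1-\bar L|}{\pi_a},$$
with the convention $0/0=0$. Take expectations, average over $a\sim\pi$, and apply Cauchy–Schwarz. This gives $\chi(\mathcal B_0W)\le d\lambda^2\chi+C\chi^{3/2}$. Including the seed,
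$$\chi(\mathcal B_\varepsilon W)\le\varepsilon|\Sigma|+d\lambda^2\chi+C\chi^{3/2}.$$

For small $\varepsilon$, this recursion preserves the interval $[0,\,2\varepsilon|\Sigma|/(1-d\lambda^2)]$. It starts at $\chi(W_0)=0$. So at every depth, the posterior of each root is within $O(\sqrt\varepsilon)$ of $\pi$ in expected total variation. Hence $\mathsf{bp}(0+)=\operatorname{Var}h=\mathsf{bp}(0)$. ∎

## References

- [AS18] E. Abbe, C. Sandon. Proof of the achievability conjectures for the general stochastic block model. *Comm. Pure Appl. Math.*, 2018.
- [BM11] M. Bayati, A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. *IEEE Trans. Inform. Theory*, 2011.
- [BMNN16] J. Banks, C. Moore, J. Neeman, P. Netrapalli. Information-theoretic thresholds for community detection in sparse networks. *COLT*, 2016.
- [CMSW25] B. Chin, E. Mossel, Y. Sohn, A. S. Wein. Stochastic block models with many communities and the Kesten–Stigum bound. arXiv:2503.03047.
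- [DHSS25] J. Ding, Y. Hua, L. Slot, D. Steurer. Low degree conjecture implies sharp computational thresholds in stochastic block model. 2025.
- [DKMZ11] A. Decelle, F. Krzakala, C. Moore, L. Zdeborová. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. *Phys. Rev. E*, 2011.
- [FJSW26] D. Fu, C. Jones, Y. Sohn, A. S. Wein. Degree-$o(n)$ optimality of Approximate Message Passing. arXiv:2611.35830.
- [FR12] A. K. Fletcher, S. Rangan. Iterative reconstruction of rank-one matrices in noise. arXiv:1202.2759.
- [HS17] S. B. Hopkins, D. Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. *FOCS*, 2017.
- [JM04] S. Janson, E. Mossel. Robust reconstruction on trees is determined by the second eigenvalue. *Ann. Probab.*, 2004.
- [KMS16] V. Kanade, E. Mossel, T. Schramm. Global and local information in clustering labeled block models. arXiv:1404.6325.
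- [Li26] Z. Li. Almost sharp equivalence between approximate message passing and low-degree polynomials. arXiv:2609.06988.
- [MW22] A. Montanari, A. S. Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. arXiv:2212.06996.
- [SW22] T. Schramm, A. S. Wein. Computational barriers to estimation from low-degree polynomials. *Ann. Statist.*, 2022.
- [SW25] Y. Sohn, A. S. Wein. Sharp phase transitions in estimation with low-degree polynomials. arXiv:2502.14407.
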